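\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\SSS}{\mathcal S}
\newcommand{\FF}{\mathscr F}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\RR}{\mathcal R}
\newcommand{\AAA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathfrak B}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Level-3 large deviations for Leray--Hopf solutions of the white-forced 3D Navier--Stokes system}
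\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove large deviations principles (LDP) of Donsker--Varadhan type for the three-dimensional Navier--Stokes system in a bounded domain. The noise is white in time and non-degenerate, and it may be smooth in space. Neither regularity nor uniqueness of solutions is assumed. Every Markov selection of Leray--Hopf solutions satisfies a level-3 LDP whose rate function is the Donsker--Varadhan entropy. All Leray--Hopf solutions obey a common upper bound, given by the mean energy of a control, and some of them satisfy the full LDP with this rate function. The two rate functions coincide if and only if uniqueness in law holds for $H^1$ initial data. The proof combines a pathwise compactness argument, a Harnack inequality for strong solutions killed at blow-up, and a gluing construction.
\end{abstract}

\tableofcontents

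\section{Introduction}

This paper establishes large deviations principles (LDP) of Donsker--Varadhan type for weak solutions of the three-dimensional Navier--Stokes system with a white-in-time force. The fluid fills a smooth bounded domain $D\subset\R^3$, and its velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u\cdot\nabla)u-\Delta u+\nabla p=h+\eta,\\
\diver u=0,\qquad u|_{\partial D}=0 .
\end{cases}
\end{equation}
Setting the viscosity equal to one is no restriction, because the force may be of any size. Let $H$ be the closure in $L^2$ of the smooth, compactly supported, divergence-free vector fields, and let $V:=H\cap H^1_0$. We write $L$ for the Stokes operator, $\{e_j\}$ for its orthonormal eigenbasis, and $0<\alpha_1\le\alpha_2\le\dots$ for its eigenvalues. With $B(u,v)$ the Leray projection of $(u\cdot\nabla)v$ and $B(u):=B(u,u)$, the problem reads
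\begin{equation}\label{NS2}
\partial_tu+Lu+B(u)=h+\partial_tW,\qquad W(t)=\sum_{j\ge1}b_j\beta_j(t)e_j ,
\end{equation}
where $h\in H$ and the $\beta_j$ are independent standard Brownian motions. Throughout the paper we assume that
\begin{equation}\label{N1}
b_j>0\quad\text{for all }j\ge 1,\qquad \sum_{j\ge1}\alpha_jb_j^2<\infty,
\end{equation}
and
\begin{equation}\label{N2}
\int_{\alpha_1}^\infty\frac{\omega(\lambda)}{\lambda^2}\,\dd\lambda<\infty,\qquad\text{where}\quad \omega(\lambda):=\max_{\alpha_j\le\lambda}\log^+\frac1{b_j}.
\end{equation}
Condition \eqref{N2} holds if $b_j\ge c\exp(-\alpha_j^{a})$ for some $c>0$ and $a<1$, so the noise may be infinitely smooth in space. All proofs apply without change to mean-zero fields on the torus, where \eqref{N2} allows a real-analytic noise.

\subsection{Main results}

Since \eqref{NS} is not known to be well posed, we first fix the class of solutions. Consider the Polish space
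\[
X:=C(\R_+;V^*)\cap L^2_{\loc}(\R_+;H),
\]
with its canonical filtration $\FF_t$ and the shifts $\theta_su:=u(s+\cdot)$. Each path $u\in X$ determines its own noise $W=\sum b_j\beta_je_j$ through the formula
\begin{equation}\label{beta}
b_j\beta_j(t):=\langle u(t)-u(0),e_j\rangle+\int_0^t\bigl(\alpha_j\langle u,e_j\rangle-\langle B(u,e_j),u\rangle-\langle h,e_j\rangle\bigr)\dd r .
\end{equation}
Each $\beta_j$ is a continuous map from $X$ to $C(\R_+)$. We call $u$ a \emph{Leray--Hopf path}, and write $u\in\LL$, if $u\in L^\infty_{\loc}(\R_+;H)\cap L^2_{\loc}(\R_+;V)$, $W\in C(\R_+;V)$, and $v:=u-W$ satisfies the energy inequality
\begin{equation}\label{EI}
\|v(t)\|^2\le\|v(s)\|^2+2\int_s^t\langle h-Lu-B(u),v\rangle\,\dd r
\end{equation}
for $s=0$ and almost every $s>0$, and for all $t\ge s$.

A \emph{solution} is a probability measure $P$ on $X$ such that $P(\LL)=1$ and the $\beta_j$ are independent standard $\FF_t$-Brownian motions. For such a measure, \eqref{EI} is the usual energy inequality in It\^o form; see \eqref{ito}. Let $\SSS(\mu)$ be the set of solutions with initial law $\mu$, and let $\SSS(x):=\SSS(\delta_x)$. For $\gamma>0$ and $M\ge1$ we put
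\[
\Lambda(\gamma,M):=\Bigl\{\mu\in\PP(H)\,\Big|\int_He^{\gamma\|x\|^2}\mu(\dd x)\le M\Bigr\},\qquad
\SSS(\gamma,M):=\bigcup_{\mu\in\Lambda(\gamma,M)}\SSS(\mu).
\]
A \emph{family of solutions} is a measurable map $x\mapsto P_x\in\SSS(x)$ on $H$, and $P_\mu:=\int P_x\,\mu(\dd x)$. It is a \emph{Markov selection} if, for every $x$ and almost every $s$, the $P_x$-conditional law of $\theta_su$ given $\FF_s$ is $P_{u(s)}$. Markov selections exist by Lemma~\ref{LA3}.

We study the empirical measures of trajectories
\[
\zeta_t:=\frac1t\int_0^t\delta_{\theta_su}\,\dd s\in\PP(X).
\]
Let $\PP_s(X)$ be the set of shift-invariant measures on $X$. We identify $Q\in\PP_s(X)$ with its stationary extension to paths defined on $\R$, and denote by $\FF^-_t$ the $\sigma$-algebra generated by $u(r)$, $-\infty<r\le t$. We write $Q_0$ for the law of $u(0)$, and $Q(\,\cdot\mid\FF_0^-)$ for the conditional law of $u|_{\R_+}$. The \emph{Donsker--Varadhan entropy} of a Markov selection $\{P_x\}$ is
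\begin{equation}\label{DVH}
\HH(Q):=\int\ent_{\FF_1}\bigl(Q(\,\cdot\mid\FF_0^-)\,\big|\,P_{u(0)}\bigr)\,\dd Q\qquad\text{for }Q\in\PP_s(X),
\end{equation}
and $\HH(Q):=+\infty$ for all other $Q$. A rate function is called \emph{good} if its level sets are compact.

\begin{theorem}\label{T1}
Assume \eqref{N1} and \eqref{N2}, and let $\{P_x\}$ be any Markov selection. Then $\HH$ is a good rate function on $\PP(X)$, and the following bounds hold for all $\gamma>0$ and $M\ge1$.
\begin{enumerate}
\item If $F\subset\PP(X)$ is closed, then
\[
\limsup_{t\to\infty}\frac1t\log\sup_{\mu\in\Lambda(\gamma,M)}P_\mu\{\zeta_t\in F\}\le-\inf_F\HH .
\]
\item If $G\subset\PP(X)$ is open, then
\[
\liminf_{t\to\infty}\frac1t\log\inf_{\mu\in\Lambda(\gamma,M)}P_\mu\{\zeta_t\in G\}\ge-\inf_G\HH .
\]
\end{enumerate}
\end{theorem}

The function $\HH$ depends on the selection, which is not explicit. Our second result concerns all solutions, and its rate function is read off the equation. Suppose that $Q\in\PP_s(X)$, that $Q(\LL)=1$, and that there is an $\FF^-_t$-predictable $\ell^2$-valued process $\varphi$ for which
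\begin{equation}\label{drift}
\tilde\beta_j(t):=\beta_j(t)-\int_0^t\varphi_j(s)\,\dd s,\qquad 0\le t\le 1,\quad j\ge1,
\end{equation}
are independent standard $\FF_t^-$-Brownian motions under $Q$. Thus $Q$ is a stationary solution of \eqref{NS2} with the additional force $\sum b_j\varphi_je_j$. We define its \emph{action} by
\begin{equation}\label{action}
\II(Q):=\frac12\,\E_Q\int_0^1|\varphi(s)|^2\,\dd s ,
\end{equation}
and set $\II(Q):=+\infty$ in all other cases.

A path is \emph{regular} on $[a,b]$ if it belongs to $C([a,b];V)\cap L^2(a,b;D(L))$. Let $\PP_{\mathrm{reg}}$ be the set of measures whose paths are almost surely regular on all bounded intervals.

\begin{theorem}\label{T2}
Assume \eqref{N1} and \eqref{N2}. Then $\II$ is a good rate function on $\PP(X)$, and there is a family of solutions $\{P^*_x\}$ such that the following bounds hold for all $\gamma>0$, $M\ge1$, closed sets $F$ and open sets $G$:
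\begin{align}
\limsup_{t\to\infty}\frac1t\log\sup_{P\in\SSS(\gamma,M)}P\{\zeta_t\in F\}&\le-\inf_F\II,\label{T2a}\\
\liminf_{t\to\infty}\frac1t\log\inf_{\mu\in\Lambda(\gamma,M)}P^*_\mu\{\zeta_t\in G\}&\ge-\inf_G\II,\label{T2b}\\
\liminf_{t\to\infty}\frac1t\log\inf_{P\in\SSS(\gamma,M)}P\{\zeta_t\in G\}&\ge-\inf_{G\cap\PP_{\mathrm{reg}}}\II.\label{T2c}
\end{align}
\end{theorem}

In \eqref{T2b}, the measures in $G$ may be carried by paths which blow up. For any $P\in\SSS(x)$ and $\eps\in(0,1)$, the solution $(1-\eps)P+\eps P^*_x$ satisfies the full LDP with rate function $\II$. Solutions with this property are therefore dense in $\SSS(x)$ in total variation. The next result shows that one cannot remove $\PP_{\mathrm{reg}}$ from \eqref{T2c} without also proving uniqueness.

\begin{theorem}\label{T3}
Assume \eqref{N1} and \eqref{N2}. For every Markov selection, $\II\le\HH$, with equality on $\PP_{\mathrm{reg}}$. Moreover, the following statements are equivalent:
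\begin{enumerate}
\item[(a)] for every $x\in V$, the set $\SSS(x)$ has one element;
\item[(b)] $\HH=\II$ for every Markov selection;
\item[(c)] $\HH=\II$ for some Markov selection;
\item[(d)] $\II$ has exactly one zero.
\end{enumerate}
\end{theorem}

Finally, we record the LDP at levels 2 and 1. The observables need not be continuous. For example, the result covers the fraction of time during which the enstrophy exceeds a given value.

\begin{corollary}\label{C4}
Let $(\{P_x\},\RR)$ be either a Markov selection with its entropy $\HH$, or the pair $(\{P_x^*\},\II)$. Let $\mu\in\Lambda(\gamma,M)$. Under $P_\mu$, the occupation measures $t^{-1}\int_0^t\delta_{u(s)}\dd s$ satisfy the LDP in $\PP(H)$ with the good rate function
\[
\RR_2(\nu):=\inf\{\RR(Q)\mid Q_0=\nu\}.
\]
For any bounded Borel map $f:H\to\R^q$, the averages $t^{-1}\int_0^tf(u(s))\dd s$ satisfy the LDP with the good rate function $y\mapsto\inf\{\RR_2(\nu)\mid\langle f,\nu\rangle=y\}$.
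\end{corollary}

\subsection{Literature review and scheme of the proof}

The theory of large deviations for time averages of Markov processes goes back to Donsker and Varadhan \cite{DV75,DV83}; see also \cite{DZ10}. For the 2D Navier--Stokes system, Gourcy \cite{Gou07} obtained a level-2 LDP for a spatially rough noise by means of Wu's criterion \cite{Wu01}. Smooth random kicks and bounded forces were treated by Jak\v si\'c, Nersesyan, Pillet and Shirikyan \cite{JNPS15,JNPS18,JNPS21}, and smooth white noise by Nersesyan \cite{Ner19} and Nersesyan, Peng and Xu \cite{NPX23}. The closest result to ours is that of Zhao \cite{Zha25}, who proved the level-3 LDP with the entropy formula for the white-forced 2D system in a bounded domain. A joint large-time and small-noise limit for semilinear equations was studied recently in \cite{BC26}. All these works concern well-posed equations.

In dimension three, the large-time theory has concentrated on existence and mixing. Stationary solutions were constructed in \cite{FG95}. Da Prato and Debussche \cite{DD03} found a strong Feller selection, and Odasso \cite{Oda07} proved exponential mixing for limits of Galerkin approximations. Flandoli and Romito \cite{FR08} constructed Markov selections and showed that each of them is strong Feller in a suitable topology. Romito \cite{Rom08,Rom09} introduced selections with a pathwise energy inequality and proved that they mix exponentially. He also showed that well-posedness is equivalent to all selections having the same invariant measure; Theorem~\ref{T3} is a large deviations counterpart of this criterion. In these results on mixing, the high modes of the noise are bounded below by a negative power of $\alpha_j$.

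Large deviations for 3D flows have been studied on a finite time interval, in a hydrodynamic or small-noise limit, by Quastel and Yau \cite{QY98} and by Gess, Heydecker and Wu \cite{GHW23}. There the lower bound is restricted to a class of sufficiently regular paths. Our bound \eqref{T2c} is of this kind and, as in \cite{GHW23}, rests on weak--strong uniqueness. We are not aware of any earlier large-time LDP for \eqref{NS}, at any level.

There are two obstacles. First, no estimate is available beyond the energy inequality. A large deviation amounts to a change of the force, and suitable deterministic forces produce non-uniqueness \cite{ABC22} and blow-up \cite{Ope26,LR26}. Singular paths therefore cannot be excluded from the start. Secondly, a Markov selection is a priori only measurable in the initial point, and a general solution is not Markov at all. The Feynman--Kac approach developed for the 2D system needs a uniform Feller property on the energy space, and is not available.

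We deal with the first obstacle by working path by path. Leray--Hopf paths form a compact set as soon as their initial values and their noises do. Hence the exponential moment of $\int\|u\|_1^2\,\dd s$ gives exponential tightness at level 3, for all solutions at once. The passage from a one-time estimate to tightness of trajectories appears in \cite{DV83} and, for the 2D system, in \cite{Zha25}. There it relies on the Feller property, which we replace by Leray's compactness argument.

For the second obstacle, we connect pieces of trajectories \emph{exactly}, since a singular solution need not be stable under small perturbations. The connections are made by strong solutions, for which we prove a Harnack inequality by coupling and change of measure, in the manner of \cite{ATW06,Wan07}. The coupling uses a low-mode feedback whose rank and gain grow to infinity in finite time. This device comes from control theory \cite{LR95,CN17,Xia20}, and it is the source of condition \eqref{N2}. It follows that all solutions, and all stationary processes of finite rate, have marginals that are absolutely continuous with respect to one measure $m$, and that sets of positive $m$-measure can be reached from everywhere. The lower bound is then obtained by gluing long blocks, inside which the flow may be singular.

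For the upper bound we use the test functions of \cite{DV83}. The action is recovered from a relative entropy as in F\"ollmer \cite{Fol85}; for finite-dimensional diffusions, compare \cite{BGL22}. We do not treat degenerate noise, and we do not decide whether the statements (a)--(d) hold.

\subsection*{Structure of the paper}

Section~\ref{S2} proves exponential tightness and an abstract upper bound. Section~\ref{S3} contains the Harnack inequality and its consequences. Section~\ref{S4} gives the lower bounds. The main results are proved in Sections~\ref{S5}--\ref{S7}. The standard facts on Leray--Hopf solutions that we need are proved in the Appendix.

\subsection*{Notation}

\begin{itemize}
\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and inner product of $H$; the brackets also denote dualities and integrals $\langle f,\nu\rangle=\int f\,\dd\nu$. We put $\|u\|_s:=\|L^{s/2}u\|$, with inner product $\langle\cdot,\cdot\rangle_s$, and $B_V(R):=\{\|u\|_1\le R\}$.
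\item $\mathsf P_\lambda$ is the orthogonal projection onto the span of the $e_j$ with $\alpha_j\le\lambda$, and $\mathsf Q_\lambda:=\mathrm{Id}-\mathsf P_\lambda$. We set $\BB_0:=\sum b_j^2$.
\item $\PP(Y)$ is the space of probability measures on a Polish space $Y$, with the weak topology.
\item $\ent_{\mathscr G}(\nu|\nu'):=\sup_f\bigl(\langle f,\nu\rangle-\log\langle e^f,\nu'\rangle\bigr)$, where $f$ runs over the bounded $\mathscr G$-measurable functions. If $\mathscr G$ is generated by a family of random variables with values in Polish spaces, it suffices to take bounded continuous functions of finitely many of them.
\item $[t]$ is the integer part of $t$. The sign $\lesssim$ hides a constant, and a subscript shows what the constant may depend on.
\end{itemize}

\section{Exponential tightness}\label{S2}

We begin with an averaging argument from \cite{DV83}.

\begin{lemma}\label{Lav}
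Let $P\in\PP(X)$, $T\ge0$ and $\delta>0$. Let $\Psi$ be an $\FF_{T+\delta}$-measurable function, bounded below, such that
\begin{equation}\label{mart}
\E_P\bigl(e^{\Psi\circ\theta_s}\mid\FF_{s+T}\bigr)\le1\qquad\text{for almost every }s\ge0 .
\end{equation}
Then $\E_P\exp\bigl(\delta^{-1}t\langle\Psi,\zeta_t\rangle\bigr)\le1$ for all $t>0$.
\end{lemma}

\begin{proof}
We have
\[
\frac t\delta\langle\Psi,\zeta_t\rangle=\frac1\delta\int_0^\delta Y_r\,\dd r,\qquad Y_r:=\sum_{k\ge0:\,r+k\delta<t}\Psi(\theta_{r+k\delta}u).
\]
The terms of $Y_r$ that precede the $k$-th one are $\FF_{r+k\delta+T}$-measurable. Successive conditioning gives $\E_Pe^{Y_r}\le1$ for almost every $r$, and Jensen's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{Ptight}
There is a function $\Phi:X\to[0,\infty]$ whose level sets are compact subsets of $\LL$, and which satisfies $\Phi(u)\ge2^{-k-1}\|u(k)\|_1^2$ for all integers $k\ge0$, with the following property. For any $\gamma,M$ there are $\kappa,C>0$ such that
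\begin{equation}\label{tight}
\E_P\exp\bigl(\kappa t\langle\Phi,\zeta_t\rangle\bigr)\le Ce^{Ct},\qquad t>0,\quad P\in\SSS(\gamma,M).
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: Construction of $\Phi$.} By \eqref{N1}, the Wiener process $W$ has its paths in $C([0,1];V)$. Choose increasing compact sets $\mathcal K_n$ in this space whose complements have probability at most $e^{-2n}$. Let $N(u)$ be the least $n\ge1$ with $W|_{[0,1]}\in\mathcal K_n$, and let $N(u)=\infty$ if there is none. Under any solution, $N\circ\theta_s$ is independent of $\FF_s$, and $\E e^{N\circ\theta_s}\le C_0$ with an absolute constant $C_0$. Define
\[
\Phi(u):=\sum_{k\ge0}2^{-k-1}\bigl(\|u(k)\|_1^2+N(\theta_ku)\bigr)\quad\text{on }\LL,\qquad\Phi:=+\infty\quad\text{off }\LL .
\]
On a level set of $\Phi$, the initial values lie in a compact subset of $H$, and the noises lie in a compact subset of $C(\R_+;V)$. By Lemma~\ref{LA1}, any sequence in the level set has a subsequence that converges in $X$ to an element of $\LL$, with convergence of the noises. Every term of the series is lower semicontinuous along this subsequence, so the limit lies in the same level set.

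\smallskip\noindent\textit{Step 2: The moment estimate.} Let $\kappa_0$ and $K$ be the constants in \eqref{energy}. Choose $\kappa$ so that $2\kappa\le\min\{\gamma,\kappa_0,1\}$ and $\kappa K<\log2$. Lemma~\ref{Lav}, with $\Psi=N\circ\theta_k-\log C_0$, $T=k$ and $\delta=1$, gives
\[
\E_P\exp\int_k^{k+t}N(\theta_su)\,\dd s\le C_0^t .
\]
Almost surely, $\theta_su\in\LL$ for almost every $s$. The Jensen and Cauchy--Schwarz inequalities and \eqref{energy} therefore yield
\begin{align*}
\E_Pe^{\kappa t\langle\Phi,\zeta_t\rangle}
&\le\sum_{k\ge0}2^{-k-1}\,\E_P\exp\Bigl(\kappa\int_k^{k+t}\bigl(\|u(s)\|_1^2+N(\theta_su)\bigr)\dd s\Bigr)\\
&\le\sum_{k\ge0}2^{-k-1}M^{1/2}e^{\kappa K(k+t)}C_0^{t/2}.
\end{align*}
The series converges, and \eqref{tight} follows.
\end{proof}

For a non-empty class $\AAA\subset\SSS(\gamma,M)$, we define the local rate
\[
\JJ_\AAA(Q):=\sup_{G\ni Q}\ \liminf_{t\to\infty}\Bigl(-\frac1t\log\sup_{P\in\AAA}P\{\zeta_t\in G\}\Bigr),
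\]
where $G$ runs over the open neighbourhoods of $Q$.

\begin{proposition}\label{Pupper}
The function $\JJ_\AAA$ has the following properties.
\begin{enumerate}
\item It is a good rate function, and the LD upper bound holds with it for closed sets, uniformly in $P\in\AAA$. If $\JJ_\AAA(Q)<\infty$, then $Q\in\PP_s(X)$ and $Q(\LL)=1$.
\item Let $\Psi$ be bounded, be continuous on each level set of $\Phi$, and satisfy the hypotheses of Lemma~\ref{Lav} for all $P\in\AAA$. Then $\langle\Psi,Q\rangle\le\delta\JJ_\AAA(Q)$ for every $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sets $\CC_a:=\{Q\mid\langle\Phi,Q\rangle\le a\}$ are compact by Prokhorov's theorem, and \eqref{tight} gives
\begin{equation}\label{tight2}
P\{\zeta_t\notin\CC_a\}\le Ce^{(C-\kappa a)t},\qquad P\in\AAA .
\end{equation}
Hence $\JJ_\AAA\ge\kappa a-C$ outside $\CC_a$. Since $\JJ_\AAA$ is lower semicontinuous by its definition, it is good, and it is finite only on measures carried by $\LL$. The upper bound follows for compact sets by taking a finite cover, and then for closed sets from \eqref{tight2}. For $f\in C_b(X)$ we have $|\langle f\circ\theta_s-f,\zeta_t\rangle|\le2s\|f\|_\infty/t$. A measure that is not shift-invariant thus has a neighbourhood which $\zeta_t$ avoids for all large $t$. This proves the first assertion.

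For the second, we may assume that $Q\in\CC_a$ for all large $a$. By Tietze's theorem, $\Psi$ agrees on $\{\Phi\le n\}$ with a continuous function bounded by $\|\Psi\|_\infty$. Every measure in $\CC_a$ gives mass at most $a/n$ to the complement of this set. Hence $\langle\Psi,\cdot\rangle$ is continuous on $\CC_a$. Given $\eps>0$, choose a neighbourhood $G$ of $Q$ such that $\langle\Psi,\cdot\rangle\ge\langle\Psi,Q\rangle-\eps$ on $G\cap\CC_a$. By Lemma~\ref{Lav} and \eqref{tight2},
\[
P\{\zeta_t\in G\}\le e^{-t(\langle\Psi,Q\rangle-\eps)/\delta}+Ce^{(C-\kappa a)t},\qquad P\in\AAA.
\]
It remains to let $a\to\infty$ and $\eps\to0$.
\end{proof}

\section{Harnack inequality and uniform irreducibility}\label{S3}

For $x\in V$, let $S_t(x)=S_t(x,W)$ be the maximal regular solution of \eqref{NS2}, and let $\tau(x)$ be its lifetime; see Lemma~\ref{LA2}. We introduce the sub-Markov kernels on $V$
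\[
K^\rho_t(x,A):=\mathbb P\Bigl\{\tau(x)>t,\ \sup_{s\le t}\|S_s(x)\|_1\le\rho,\ S_t(x)\in A\Bigr\},\qquad K_t:=K_t^\infty .
\]
For each $\rho\le\infty$ they form a semigroup. By weak--strong uniqueness,
\begin{equation}\label{dom}
P\{u(t)\in A\}\ge K_t(x,A)\qquad\text{for all }x\in V,\ P\in\SSS(x).
\end{equation}

\subsection{Harnack inequality for strong solutions}

\begin{proposition}\label{PH}
For any $\rho,t>0$ there is $C>0$ such that, for all $x,y\in B_V(\rho)$ and all Borel functions $f:V\to[0,1]$,
\begin{align}
\bigl(K^\rho_tf(x)\bigr)^2&\le e^{C\|x-y\|}K_t^{3\rho}f(y),\label{H1}\\
K_t^\rho f(x)&\le K_t^{3\rho}f(y)+\bigl(e^{C\|x-y\|}-1\bigr)^{1/2}.\label{H2}
\end{align}
\end{proposition}

\begin{proof}
\textit{Step 1: Choice of the gains.} Put
\[
\delta_k:=2^{-k}\bigl(4\omega(2^{k+1})+6(k+1)\bigr).
\]
As $\omega$ is non-decreasing, \eqref{N2} implies that $\sum\delta_k<\infty$. Fix an integer $k_0\ge1$ such that
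\[
s_\infty:=\sum_{k\ge k_0}\delta_k\le t,\qquad 2^{k_0}\ge\max\{\alpha_1,4C_1\rho^4\},
\]
where $C_1$ is a constant, depending only on $D$, that appears below. Divide $[0,s_\infty)$ into consecutive intervals $J_k$ of length $\delta_k$, $k\ge k_0$, and let $\lambda(s):=2^k$ on $J_k$. Then
\begin{equation}\label{gain}
\frac12\int_0^s\lambda\,\dd r\ge2\omega(2^k)+3k\qquad\text{for }s\in J_k,\ k>k_0 .
\end{equation}

\noindent\textit{Step 2: The controlled difference.} Let $u:=S(x,W)$ and $\sigma:=t\wedge\inf\{s\mid\|u(s)\|_1>\rho\}$. For $s<\sigma\wedge s_\infty$, consider
\begin{equation}\label{weq}
\partial_sw+Lw+\lambda\mathsf P_\lambda w+\mathsf Q_\lambda\bigl(B(u+w)-B(u)\bigr)=0,\qquad w(0)=y-x .
\end{equation}
As for \eqref{NS2}, this problem has a unique regular solution as long as $\|w\|_1$ stays bounded, and the solution is adapted. We have $B(u+w)-B(u)=B(u,w)+B(w,u+w)$. While $\|w\|_1\le3\rho$, estimate \eqref{B2} therefore gives
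\begin{equation}\label{Bdiff}
\|B(u+w)-B(u)\|_{i-1}\lesssim\rho\,\|w\|_i^{1/2}\|w\|_{i+1}^{1/2},\qquad i=0,1 .
\end{equation}
Multiplying \eqref{weq} by $L^iw$ and using Young's inequality, we find
\[
\frac12\frac{\dd}{\dd s}\|w\|_i^2+\frac12\|w\|_{i+1}^2+\lambda\|\mathsf P_\lambda w\|_i^2\le C_1\rho^4\|w\|_i^2 .
\]
Now $\|w\|_{i+1}^2\ge\lambda\|\mathsf Q_\lambda w\|_i^2$ and $\lambda\ge4C_1\rho^4$, so
\begin{equation}\label{decay}
\|w(s)\|_i^2\le\|x-y\|_i^2\exp\Bigl(-\frac12\int_0^s\lambda\,\dd r\Bigr),\qquad i=0,1 .
\end{equation}
In particular $\|w\|_1\le2\rho$. Thus $w$ exists on $[0,\sigma\wedge s_\infty)$ and satisfies \eqref{decay} there. If $\sigma\ge s_\infty$, then $w(s)\to0$ in $V$ as $s\uparrow s_\infty$.

\smallskip\noindent\textit{Step 3: Cost of the control.} The function $u+w$ solves \eqref{NS2} with the additional force
\[
g:=\mathsf P_\lambda\bigl(B(u+w)-B(u)\bigr)-\lambda\mathsf P_\lambda w .
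\]
Set $g:=0$ after the time $\sigma\wedge s_\infty$, and put $\varphi_j:=\langle g,e_j\rangle/b_j$. By \eqref{Bdiff} with $i=0$, we have $\|g\|^2\lesssim_\rho\lambda^2\|w\|\|w\|_1$. Since $g=\mathsf P_\lambda g$, it follows from \eqref{decay} that
\[
|\varphi(s)|^2\lesssim_\rho\|x-y\|\,\lambda(s)^2\exp\Bigl(2\omega(\lambda(s))-\frac12\int_0^s\lambda\,\dd r\Bigr).
\]
By \eqref{gain}, the right-hand side is at most $\|x-y\|4^ke^{-3k}$ on $J_k$ for $k>k_0$. Hence, almost surely,
\begin{equation}\label{cost}
\int_0^t|\varphi|^2\,\dd s\le C\|x-y\|,\qquad C=C(\rho,t).
\end{equation}

\noindent\textit{Step 4: Change of measure.} Let
\[
Z:=\exp\Bigl(-\sum_j\int_0^t\varphi_j\,\dd\beta_j-\frac12\int_0^t|\varphi|^2\dd s\Bigr).
\]
By \eqref{cost}, $\E Z=1$, and both $\E Z^2$ and $\E Z^{-1}$ are at most $e^{C\|x-y\|}$. Under $Z\mathbb P$, the process $\widetilde W:=W+\int_0^\cdot g\,\dd s$ has the law of $W$.

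Let $\Omega_\rho$ be the event that $\tau(x)>t$ and $\|u\|_1\le\rho$ on $[0,t]$. On this event, $S(y,\widetilde W)=u+w$ on $[0,s_\infty)$, and the $V$-norm of this function is at most $3\rho$. So $S(y,\widetilde W)$ survives beyond $s_\infty$, equals $u$ at that time, and then coincides with $u$ up to time $t$. Consequently,
\[
\E\bigl(Zf(u(t));\Omega_\rho\bigr)\le K_t^{3\rho}f(y).
\]
Inequality \eqref{H1} follows from the Cauchy--Schwarz inequality and $f^2\le f$. Inequality \eqref{H2} follows from $\E|1-Z|\le(\E Z^2-1)^{1/2}$.
\end{proof}

\subsection{Uniform irreducibility}

Our reference measure is $m:=K_1(0,\cdot)$. We also regard it as a measure on $H$ carried by $V$.

\begin{corollary}\label{Cirr}
The following properties hold.
\begin{enumerate}
\item $m\ne0$, and $K_t(x,\cdot)$ is equivalent to $m$ for all $t>0$ and $x\in V$.
\item For any $R,\eps>0$ there are $\rho,p>0$ such that $K^\rho_t(y,A)\ge p$ whenever $y\in B_V(R)$, $t\in[1,2]$ and $m(A)\ge\eps$.
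\end{enumerate}
\end{corollary}

\begin{proof}
Letting $\rho\to\infty$ in the implication $K_t(y,A)=0\Rightarrow K^\rho_t(x,A)=0$, which follows from \eqref{H1}, we see that for fixed $t$ all the measures $K_t(x,\cdot)$ are equivalent. They are non-zero for small $t$ by Lemma~\ref{LA2}, and hence for all $t$ by the semigroup property. The identity $K_{s+t}(x,\cdot)=\int K_s(x,\dd y)K_t(y,\cdot)$ shows that their equivalence class does not depend on $t$.

Choose $\rho_0\ge R$ with $K_1^{\rho_0}(0,V)\ge m(V)-\eps/2$. Then $K_1^{\rho_0}(0,A)\ge\eps/2$, and \eqref{H1} gives $K_1^{3\rho_0}(y,A)\ge e^{-C\|y\|}\eps^2/4$. This proves the second assertion for $t=1$. For $t\in[1,2]$ and $\rho\ge3\rho_0$, we have
\[
K^\rho_t(y,A)\ge K_1^{3\rho_0}(y,V)\inf_{z\in B_V(3\rho_0)}K^\rho_1(z,A).
\]
We conclude by the case $t=1$, applied with the radius $3\rho_0$.
\end{proof}

Let $\mathcal O(u)$ be the set of $t>0$ such that $u$ is regular on a neighbourhood of $t$. By Lemma~\ref{LA2} and Fubini's theorem, every solution $P$ satisfies $P\{t\in\mathcal O(u)\}=1$ for almost every $t$.

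\begin{lemma}\label{Lac}
The following properties hold.
\begin{enumerate}
\item If $P$ is a solution and $P\{t\in\mathcal O(u)\}=1$, then the law of $u(t)$ is absolutely continuous with respect to $m$.
\item For any $\gamma,M$ there is $R_0$ with the following property: for each $P\in\SSS(\gamma,M)$ there is $s\in(0,1)$ such that
\[
P\{\theta_su\in\LL\}=1,\qquad P\{u(s)\in B_V(R_0)\}\ge1/2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $t\in\mathcal O(u)$, then for some rational $s<t$ the path coincides on $[s,t]$ with the regular solution issued from $u(s)$. The increments of $W$ after time $s$ are independent of $\FF_s$. Hence
\[
P\{u(t)\in A\}\le\sum_{s\in\mathbb Q\cap(0,t)}\E_P\bigl(K_{t-s}(u(s),A);\,u(s)\in V\bigr),
\]
and the right-hand side vanishes if $m(A)=0$. For the second assertion, note that \eqref{energy} bounds $\E_P\int_0^1\|u\|_1^2\dd s$ uniformly in $P\in\SSS(\gamma,M)$, and apply Chebyshev's inequality and Lemma~\ref{LA1}.
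\end{proof}

\subsection{Regularity of Markov selections}

Under different assumptions on the noise, properties of the following type were proved in \cite{FR08}. The comparison with the strong solution over a short time is taken from that paper.

\begin{proposition}\label{PM}
Let $\{P_x\}$ be a Markov selection.
\begin{enumerate}
\item For every $x\in H$ and every $t>0$, the Markov property holds at time $t$, and the law of $u(t)$ under $P_x$ is absolutely continuous with respect to $m$.
\item For any $t,R>0$, the law of $\theta_tu$ under $P_x$ is continuous in total variation as a function of $x\in B_V(R)$, where the ball carries the topology of $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a pair $(y,r)$ \emph{good} if $P_y$ has the Markov property at time $r$ and $P_y\{r\in\mathcal O(u)\}=1$. The good pairs form a Borel set, since the Markov property at a given time amounts to countably many identities between jointly measurable functions. For each $y$, the pair $(y,r)$ is good for almost every $r$. By Fubini's theorem, for almost every $r$ it is good for $m$-almost every $y$.

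Given $(x,t)$, choose $s\in(0,t)$ such that $(x,s)$ is good and $(y,t-s)$ is good for $m$-almost every $y$. By Lemma~\ref{Lac}, the pair $(u(s),t-s)$ is good $P_x$-almost surely. Applying the Markov property first at $s$ and then at $t-s$, we find that $(x,t)$ is good. This proves the first assertion.

Given $\eps>0$, use Lemma~\ref{LA2} to choose $\rho\ge R$ and $s<t$ such that $K_s^\rho(x,V)\ge1-\eps$ on $B_V(R)$. For a Borel function $F:X\to[0,1]$, put $f(z):=\langle F\circ\theta_{t-s},P_z\rangle$. By the Markov property, weak--strong uniqueness, \eqref{H2} and \eqref{dom},
\[
\langle F\circ\theta_t,P_x\rangle\le K_s^\rho f(x)+\eps\le\langle F\circ\theta_t,P_y\rangle+\bigl(e^{C\|x-y\|}-1\bigr)^{1/2}+\eps
\]
for $x,y\in B_V(R)$. The constant $C$ does not depend on $F$, and the second assertion follows.
\end{proof}

\section{LD lower bounds}\label{S4}

In this section $\RR$ stands either for the entropy $\HH$ of a fixed Markov selection $\{P_x\}$, or for the action $\II$. We also fix a family of solutions $\{P^0_x\}$; in the first case we take $P^0_x=P_x$.

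\subsection{Change of measure on one block}

\begin{lemma}\label{Lblock}
Let $r:=\RR(Q)<\infty$. Then $Q_0\ll m$. Moreover, for each $\eps>0$ there are solutions $P^T\in\SSS(Q_0)$ and events $\Gamma_T$ in the space of two-sided paths, $T=1,2,\dots$, such that $\liminf_TQ(\Gamma_T)>0$ and
\begin{equation}\label{block}
P^T(E)\ge e^{-(r+\eps)T}Q(E\cap\Gamma_T),\qquad E\in\FF_T .
\end{equation}
If $\RR=\HH$, one can take $P^T=P_{Q_0}$.
\end{lemma}

\begin{proof}
\textit{Step 1: The entropy.} Let $\widehat Q$ be the measure that agrees with $Q$ on $\FF_0^-$ and then continues according to $P_{u(0)}$. The chain rule for relative entropy, the stationarity of $Q$, and the Markov property at integer times give
\begin{equation}\label{chain}
\ent_{\FF_T^-}(Q|\widehat Q)=T\HH(Q).
\end{equation}
Let $\ell_T$ be the logarithm of the corresponding density, and set $\Gamma_T:=\{\ell_T\le(r+\eps)T\}$. Since $\widehat Q=P_{Q_0}$ on $\FF_T$, inequality \eqref{block} holds. The negative part of $\ell_T$ has $Q$-mean at most $1$, so
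\[
Q(\Gamma_T^c)\le\frac{rT+1}{(r+\eps)T}\to\frac r{r+\eps}<1 .
\]
Finally, $Q\ll P_{Q_0}$ on $\FF_1$. Lemma~\ref{Lac} and stationarity imply that $Q_0\ll m$.

\smallskip\noindent\textit{Step 2: The action.} Extend the drift to $\R_+$ by $\varphi(n+t):=\varphi(t)\circ\theta_n$, $0<t\le 1$. The processes \eqref{drift} are then Brownian motions on $\R_+$. We work with the usual augmentation of $\FF_t^-$. For $a>0$, define
\[
\sigma:=T\wedge\inf\Bigl\{t\,\Big|\int_0^t|\varphi|^2\dd s\ge a\Bigr\},\qquad Y:=\sum_j\int_0^\sigma\varphi_j\,\dd\tilde\beta_j,
\]
and $Z:=\exp\bigl(-Y-\frac12\int_0^\sigma|\varphi|^2\dd s\bigr)$. By Girsanov's theorem, $ZQ$ is a probability measure that agrees with $Q$ on $\FF_0^-$, and under it the $\beta_j(\cdot\wedge\sigma)$ are stopped independent Brownian motions. Its paths belong to $\LL$, because this is true for $Q$.

Follow these paths up to time $\sigma$, and continue them according to $P^0_{u(\sigma)}$. By Lemma~\ref{LA3}, the resulting law $P^{T,a}$ belongs to $\SSS(Q_0)$. By construction,
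\begin{equation}\label{degir}
P^{T,a}(E)\ge\E_Q\Bigl(Z;\,E\cap\Bigl\{\int_0^T|\varphi|^2\dd s<a\Bigr\}\Bigr),\qquad E\in\FF_T .
\end{equation}
Suppose that $m(A)=0$. By Lemma~\ref{Lac}, for almost every $t\in(0,1)$ the event $\{u(t)\in A\}$ is null for all the solutions $P^{1,a}$, $a\in\mathbb N$. It is then $Q$-null by \eqref{degir}. Thus $Q_0\ll m$.

Now take $a:=(2r+\eps)T$, $P^T:=P^{T,a}$, and
\[
\Gamma_T:=\Bigl\{\int_0^T|\varphi|^2\dd s<a,\ Y\le\eps T/2\Bigr\}.
\]
On $\Gamma_T$ we have $Z\ge e^{-(r+\eps)T}$, which gives \eqref{block}. Since $\E_Q\int_0^T|\varphi|^2\dd s=2rT$ and $\E_QY^2\le a$,
\[
Q(\Gamma_T^c)\le\frac{2r}{2r+\eps}+\frac{4a}{\eps^2T^2}\to\frac{2r}{2r+\eps}<1 .\qedhere
\]
\end{proof}

\subsection{Gluing the blocks}

\begin{proposition}\label{Plower}
Let $\RR(Q)<\infty$, let $G$ be an open neighbourhood of $Q$, and let $\eps>0$. Then there are families of solutions $\{P^{(n)}_x\}$, $n\ge1$, such that for all $\gamma,M$,
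\begin{equation}\label{lower}
\liminf_{t\to\infty}\frac1t\log\inf_{\mu\in\Lambda(\gamma,M)}P^{([t])}_\mu\{\zeta_t\in G\}\ge-\RR(Q)-\eps .
\end{equation}
If $\RR=\HH$, one can take $P^{(n)}_x=P_x$. If $\RR=\II$ and $Q\in\PP_{\mathrm{reg}}$, then \eqref{lower} also holds with the infimum taken over all solutions in $\SSS(\gamma,M)$.
\end{proposition}

\begin{proof}
\textit{Step 1: Decomposition of $Q$.} Every bounded Lipschitz function on $X$ is a uniform limit of continuous functions that depend only on a bounded time interval. We may therefore assume that
\[
G=\{Q'\mid|\langle F,Q'\rangle-\langle F,Q\rangle|<3\delta\},
\]
where $F:X\to\R^q$ is bounded, continuous and $\FF_\ell$-measurable for some $\ell$.

By Birkhoff's theorem, the forward and backward time averages of $F$ converge $Q$-almost surely to the same shift-invariant limit $\bar F$. In particular, $\bar F$ has an $\FF_0^-$-measurable version. Partition the range of $\bar F$ by finitely many cubes of diameter less than $\delta$. Let $\Omega_1,\dots,\Omega_k$ be those preimages for which $p_i:=Q(\Omega_i)>0$, and put $Q^i:=Q(\,\cdot\mid\Omega_i)$.

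The measures $Q^i$ are stationary, and $|\bar F-\langle F,Q^i\rangle|\le\delta$ holds $Q^i$-almost surely. Conditioning on an event in $\FF_0^-$ changes neither the conditional law in \eqref{DVH} nor the drift in \eqref{drift}. Hence
\[
Q=\sum_ip_iQ^i,\qquad\RR(Q)=\sum_ip_ir_i,\qquad r_i:=\RR(Q^i)<\infty .
\]

\noindent\textit{Step 2: The blocks.} Apply Lemma~\ref{Lblock} to each $Q^i$, and call the resulting solutions and events $P^{i,T}$ and $\Gamma^i_T$. Choose $c>0$ with $\liminf_TQ^i(\Gamma_T^i)>4c$ for all $i$. Since $Q^i_0(V)=1$, there is $R$ with $Q_0^i(B_V(R))>1-c$ for all $i$. Consider the $\FF_T$-measurable events
\[
E_i(T):=\Bigl\{\Bigl|\frac1T\int_0^{T-\ell}F(\theta_su)\,\dd s-\langle F,Q^i\rangle\Bigr|<2\delta,\ \ u(T)\in B_V(R)\Bigr\}.
\]
For large $T$ we have $Q^i(E_i(T)\cap\Gamma_T^i)\ge2c$. The conditional probability of this event given $u(0)=x$ is then at least $c$ on a set $A_i(T)$ of $Q_0^i$-measure at least $c$.

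Disintegrate $P^{i,T}$ with respect to $u(0)$, and apply \eqref{block} to the events $E_i(T)\cap\{u(0)\in A\}$. After removing a $Q^i_0$-null set from $A_i(T)$, we may assume that $A_i(T)\subset V$, and we obtain a family of solutions $\{P_x^{i,T}\}$ with
\begin{equation}\label{blocks}
P_x^{i,T}(E_i(T))\ge c\,e^{-(r_i+\eps)T},\qquad x\in A_i(T).
\end{equation}
Outside $A_i(T)$ we set $P^{i,T}_x:=P^0_x$. Since $Q_0^i\ll m$, there is $c'>0$, independent of $T$, such that $m(A_i(T))\ge c'$.

\smallskip\noindent\textit{Step 3: Gluing.} For large $n$, put $T_i:=[p_in]$, $s_1:=2$ and $s_{i+1}:=s_i+T_i+1$. Define $P_x^{(n)}$ as follows. On $[0,2]$, use $P^0_x$. On $[s_i,s_i+T_i]$, use $P^{i,T_i}_{u(s_i)}$. From time $s_i+T_i$, use $P^0_{u(s_i+T_i)}$, until $s_{i+1}$ if $i<k$ and for ever if $i=k$. For the finitely many remaining $n$, put $P^{(n)}_x:=P^0_x$.

By Lemma~\ref{LA3}, these are families of solutions. They do not depend on $\gamma$ and $M$. If $\RR=\HH$, every piece is taken from the Markov selection, so $P_x^{(n)}=P_x$ by Proposition~\ref{PM}.

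Consider the event
\[
\Sigma_n:=\bigcap_{i=1}^k\bigl\{u(s_i)\in A_i(T_i),\ \theta_{s_i}u\in E_i(T_i)\bigr\}.
\]
Let $n=[t]$. The intervals $[s_i,s_i+T_i-\ell]$ cover $[0,t]$ up to a set of bounded length, and $T_i/t\to p_i$. Hence $\Sigma_n\subset\{\zeta_t\in G\}$ for large $t$.

Let $R_0$ be given by Lemma~\ref{Lac}, and let $p$ be given by Corollary~\ref{Cirr} for the radius $\max\{R,R_0\}$ and the number $c'$. Let $s$ be the time that Lemma~\ref{Lac} provides for $P^0_\mu$. Conditioning at time $s$ and using \eqref{dom}, we see that $u(2)\in A_1(T_1)$ with probability at least $p/2$. On $E_i(T_i)$ the $i$-th block ends in $B_V(R)$. One unit of time later, the path is in $A_{i+1}(T_{i+1})$ with conditional probability at least $p$. Together with \eqref{blocks}, this gives
\begin{equation}\label{glued}
P_\mu^{(n)}(\Sigma_n)\ge\frac12(cp)^k\exp\Bigl(-\sum_i(r_i+\eps)T_i\Bigr)\ge\frac12(cp)^ke^{-(\RR(Q)+\eps)n},
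\end{equation}
which proves \eqref{lower}.

\smallskip\noindent\textit{Step 4: Regular measures.} Let $Q\in\PP_{\mathrm{reg}}$. Then each $Q^i$ is in $\PP_{\mathrm{reg}}$, and we may add to the definition of $E_i(T)$ the requirement that $u$ be regular on $[0,T]$. The left-hand side of \eqref{blocks} is now the probability that $\tau(x)>T$ and that $S(x)$ belongs to $E_i(T)$. The connections in Step 3 were also estimated by means of regular solutions only.

By the Markov property of the regular solution, for every $s\in(0,1)$ and $y\in B_V(R_0)$ the regular solution issued from $y$ at time $s$ survives until $s_k+T_k$ and realises $\Sigma_n$ with probability at least $(cp)^ke^{-(\II(Q)+\eps)n}$. For an arbitrary $P\in\SSS(\gamma,M)$, choose $s$ as in Lemma~\ref{Lac}. By weak--strong uniqueness, on the event $\{u(s)\in B_V(R_0)\}$ the path coincides with that regular solution as long as the latter exists. Hence \eqref{glued} holds for $P$.
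\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S5}

The lower bound is Proposition~\ref{Plower} with $\RR=\HH$. It implies that $\JJ_\AAA\le\HH$ for the class $\AAA:=\{P_\mu\mid\mu\in\Lambda(\gamma,M)\}$. In view of Proposition~\ref{Pupper}, the upper bound and the goodness of $\HH$ will follow once we show that
\begin{equation}\label{HleJ}
\HH(Q)\le\JJ_\AAA(Q).
\end{equation}
We may assume that the right-hand side is finite, so that $Q\in\PP_s(X)$.

\smallskip\noindent\textit{Step 1: Test functions.} Let $T\ge0$ be an integer, and let
\[
f(u)=g\bigl(u(t_1),\dots,u(t_n)\bigr),\qquad g\in C_b((V^*)^n),\quad t_i\in[0,T+1].
\]
Denote by $u\oplus u'$ the path that follows $u$ on $[0,T]$ and then follows $u'$. Put
\[
\hat f(u):=\log\int_Xe^{f(u\oplus u')}P_{u(T)}(\dd u')
\]
if $u(T)\in H$, and $\hat f(u):=0$ otherwise. By Proposition~\ref{PM}, the bounded function $\Psi:=f-\hat f$ satisfies \eqref{mart} with $\delta=1$ for all $P\in\AAA$.

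On a level set of $\Phi$, the value $u(T)$ is bounded in $V$. The map $u\mapsto u(T)$ is therefore continuous from this set to $H$. By Proposition~\ref{PM}, the law of $(u'(t_i-T))_{t_i>T}$ under $P_{u(T)}$ then depends continuously on $u$ in total variation. It follows that $\hat f$ is continuous on the level set. Proposition~\ref{Pupper} gives
\[
\langle f-\hat f,Q\rangle\le\JJ_\AAA(Q).
\]

\noindent\textit{Step 2: Identification of the entropy.} Let $\widehat Q$ be as in the proof of Lemma~\ref{Lblock}, and let $f_T:=f\circ\theta_{-T}$. By stationarity and Jensen's inequality,
\[
\langle\hat f,Q\rangle\le\log\langle e^{\hat f},Q\rangle=\log\langle e^{f_T},\widehat Q\rangle .
\]
Hence $\langle f_T,Q\rangle-\log\langle e^{f_T},\widehat Q\rangle\le\JJ_\AAA(Q)$. The functions $f_T$ exhaust the bounded continuous functions of finitely many values $u(t)$ with $t\le1$. Taking the supremum, we obtain $\ent_{\FF_1^-}(Q|\widehat Q)\le\JJ_\AAA(Q)$, which is \eqref{HleJ}. \qed

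\section{Proof of Theorem~\ref{T2}}\label{S6}

Let $\JJ$ be the local rate of the class $\AAA=\SSS(\gamma,M)$. In the first two steps we show that $\II\le\JJ$. Fix $Q$ with $\JJ(Q)<\infty$. By Proposition~\ref{Pupper}, $Q$ is stationary and $Q(\LL)=1$.

\smallskip\noindent\textit{Step 1: Entropy of the noise.} Let $\delta\in(0,1]$ and $T\ge0$. Let $f$ be a bounded continuous function of finitely many values $u(t)$ with $t\le T$, and of finitely many increments $\beta_j(T+s)-\beta_j(T)$ with $s\le\delta$. Let $\hat f$ be the logarithm of the integral of $e^f$ over these increments with respect to Wiener measure. Both $f$ and $\hat f$ are continuous on $X$, and $\Psi:=f-\hat f$ satisfies \eqref{mart} for every solution. Hence $\langle f-\hat f,Q\rangle\le\delta\JJ(Q)$.

Let $Q^\delta$ be the $Q$-law of the pair $(u|_{(-\infty,0]},\beta|_{[0,\delta]})$. Let $\widehat Q^\delta$ be the product of its first marginal and the law of a sequence of independent Brownian motions. Arguing as in Step 2 of Section~\ref{S5}, we get
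\begin{equation}\label{entnoise}
\ent(Q^\delta|\widehat Q^\delta)\le\delta\JJ(Q).
\end{equation}

\noindent\textit{Step 2: Construction of the drift.} Estimate \eqref{entnoise} implies that each $\beta_j(\delta)$ is $Q$-integrable. Let $\psi$ be a bounded $\FF_0^-$-measurable vector with finitely many non-zero components. The function $\sum\psi_j\beta_j(\delta)-\delta|\psi|^2/2$ has an exponential of mean one under $\widehat Q^\delta$. The entropy inequality thus gives
\[
\E_Q\sum_j\psi_j\beta_j(\delta)\le\delta\JJ(Q)+\frac\delta2\,\E_Q|\psi|^2 .
\]
By stationarity, the same holds on any time interval of length $\delta$. Summing over a partition of $[0,1]$, we find that
\[
\E_Q\sum_j\int_0^1\psi_j\,\dd\beta_j\le\JJ(Q)+\frac12\,\E_Q\int_0^1|\psi|^2\dd s
\]
for every bounded simple $\FF_t^-$-predictable process $\psi$ with finitely many components.

Replacing $\psi$ by its multiples, we see that the left-hand side is a linear functional of norm at most $(2\JJ(Q))^{1/2}$ on a dense subspace of the Hilbert space of square-integrable predictable $\ell^2$-valued processes. By the Riesz theorem, it is represented by a predictable process $\varphi$ with
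\[
\frac12\,\E_Q\int_0^1|\varphi|^2\dd s\le\JJ(Q).
\]
The representation means that the processes $\tilde\beta_j$ in \eqref{drift} are continuous martingales. They have the same quadratic covariations as the $\beta_j$. These equal $\delta_{ij}t$, because by \eqref{entnoise} the law of $\beta|_{[0,1]}$ is absolutely continuous with respect to Wiener measure. By L\'evy's theorem, the $\tilde\beta_j$ are independent Brownian motions. Hence $\II(Q)\le\JJ(Q)$.

Proposition~\ref{Pupper} now gives \eqref{T2a}. It also shows that $\JJ$, and therefore $\II$, has a zero.

\smallskip\noindent\textit{Step 3: Construction of $P^*$.} Fix a countable base of the topology of $\PP(X)$. For each set $G$ in the base with $\inf_G\II<\infty$, and each integer $l\ge1$, choose $Q\in G$ with $\II(Q)\le\inf_G\II+1/l$, and apply Proposition~\ref{Plower} with $\eps=1/l$. This gives countably many sequences of families of solutions, which we enumerate as $\{P_x^{i,(n)}\}_{n\ge1}$, $i\ge1$. Define
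\[
P_x^*:=\frac6{\pi^2}\sum_{i,n\ge1}2^{-i}n^{-2}P_x^{i,(n)} .
\]
A mixture of solutions is a solution. For fixed $i$, the weight of $P^{i,([t])}_x$ decays only polynomially in $t$. Hence \eqref{lower} implies \eqref{T2b} for the sets of the base, and so for all open sets.

In turn, \eqref{T2b} shows that $\JJ\le\II$. Thus $\II=\JJ$ is a good rate function. Finally, \eqref{T2c} is the last assertion of Proposition~\ref{Plower}. \qed

\begin{remark}
There are regular measures of finite action, so \eqref{T2c} is not vacuous. Indeed, take $R$ with $m(B_V(R))>0$. By Corollary~\ref{Cirr}, there are $\rho,p>0$ such that the solution issued from $0$ stays in $B_V(\rho)$ up to time $n$ with probability at least $p^n$. Applying \eqref{T2a} to the closed set $\{Q\mid Q_0(B_V(\rho))=1\}$, we find a measure in this set with $\II(Q)\le\log(1/p)$. Its paths are bounded in $V$, and by \eqref{degir} their noise is almost surely admissible in the sense of the Appendix. They are regular by Lemma~\ref{LA2}.
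\end{remark}

\section{Proofs of Theorem~\ref{T3} and Corollary~\ref{C4}}\label{S7}

\begin{proof}[Proof of Theorem~\ref{T3}]
\textit{Step 1: Comparison of the rate functions.} We have shown that $\II$ is the local rate of $\SSS(\gamma,M)$, and that $\HH$ is the local rate of a subclass. Hence $\II\le\HH$. By \eqref{T2c}, the local rate of any subclass is at most $\II$ on $\PP_{\mathrm{reg}}$.

\smallskip\noindent\textit{Step 2: The entropy has exactly one zero.} A zero exists by Theorem~\ref{T1}. By \eqref{chain}, every zero has the form $P_\nu$, where $\nu$ is an invariant measure of the selection. Any invariant measure satisfies $\nu\ll m$ by Proposition~\ref{PM}, and $\nu\ge\nu K_1$ by \eqref{dom}. It is therefore equivalent to $m$. If there were two invariant probability measures, the positive and negative parts of their difference would be invariant and mutually singular. This is impossible.

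\smallskip\noindent\textit{Step 3: The equivalences.} If (a) holds, then $P_0=P_0^*$ for every Markov selection, and (b) follows from the uniqueness of the rate function in an LDP. Clearly (b) implies (c), and (c) implies (d) by Step 2.

Assume (d), and let $\{P_x\}$ and $\{P'_x\}$ be two Markov selections. The zeros of their entropies are zeros of $\II$, so they coincide. By Step 2, $P_y=P'_y$ for $m$-almost every $y$. Let $x\in V$ and $t>0$. On the event $\{\tau(x)>t\}$, both $P_x$ and $P'_x$ follow the regular solution up to time $t$ and then restart from $u(t)$, whose law on this event is $K_t(x,\cdot)\ll m$. So the two measures agree on $\{\tau(x)>t\}$. Letting $t\to0$, we obtain $P_x=P'_x$.

By Lemma~\ref{LA3}, for any $a>0$ and $f\in C_b(V^*)$, the maximum and the minimum of $\int_0^\infty e^{-at}\E_Pf(u(t))\,\dd t$ over $\SSS(x)$ are attained by Markov selections. For $x\in V$ they are therefore equal. By the uniqueness of the Laplace transform, all elements of $\SSS(x)$ have the same one-time marginals.

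Now let $P,P'\in\SSS(x)$ with $x\in V$. For almost every $s$, under both measures, $u(s)\in V$ almost surely and the conditional law of $\theta_su$ given $\FF_s$ belongs to $\SSS(u(s))$. For such $s$, the conditional law of $u(s+r)$ given $\FF_s$ is the same function of $u(s)$ under $P$ and under $P'$. By induction, the finite-dimensional distributions at these times agree. Hence $P=P'$, which proves (a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C4}]
\textit{Step 1: Level 2.} The contraction principle gives the LDP for the occupation measures in $\PP(V^*)$. By \eqref{energy}, they are exponentially tight in $\PP(H)$, and $\RR_2$ is finite only on measures carried by $V$. The inverse contraction principle \cite[Lemma~4.1.5 and Theorem~4.2.4]{DZ10} gives the LDP in $\PP(H)$.

\smallskip\noindent\textit{Step 2: Time spent in a small set.} We claim that for any $a,b>0$ there is $\eps>0$ such that $m(A)\le\eps$ implies
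\begin{equation}\label{small}
\limsup_{t\to\infty}\frac1t\log P_\mu\Bigl\{\frac1t\int_0^t\mathbf 1_A(u(s))\,\dd s>a\Bigr\}\le-b .
\end{equation}
By \eqref{energy}, there is $R$ such that the time spent outside $B_V(R)$ during $[0,t]$ exceeds $at/4$ with probability $O(e^{-bt})$. Choose $\rho\ge R$ and $\delta\le a/(4b)$ such that $K^\rho_\delta(y,V)\ge1-a/16$ on $B_V(R)$. By \eqref{H1} and the relation $K_\delta(0,\cdot)\ll m$, we have $K_\delta^\rho(y,A)\le a/16$ on $B_V(R)$ if $\eps$ is small enough.

Hence, for almost every $s$, we have $P_\mu\{u(s+\delta)\in A\mid\FF_s\}\le a/8$ on the event $\{u(s)\in B_V(R)\}$. It follows that
\[
\Psi(u):=\mathbf 1_{B_V(R)}(u(0))\mathbf 1_A(u(\delta))-a/4
\]
satisfies \eqref{mart} with $T=0$. Lemma~\ref{Lav} gives $P_\mu\{\langle\Psi,\zeta_t\rangle>a/4\}\le e^{-bt}$. Outside the two exceptional events, the time spent in $A$ is at most $\delta+3at/4$. This proves \eqref{small}.

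\smallskip\noindent\textit{Step 3: Level 1.} By Lusin's theorem, there are uniformly bounded continuous maps $f_n:H\to\R^q$ that agree with $f$ outside open sets $A_n$ with $m(A_n)\to0$. By \eqref{small}, the averages of $f_n$ are exponentially good approximations of those of $f$.

Apply the level-2 lower bound to the open sets $\{\nu\mid\nu(A_n)>a\}$. Together with \eqref{small}, it shows that $\nu(A_n)\to0$ uniformly on the level sets of $\RR_2$. Hence $\langle f_n,\nu\rangle\to\langle f,\nu\rangle$ uniformly on these sets. These two properties are the hypotheses of the extended contraction principle \cite[Theorem~4.2.23]{DZ10}, which yields the result.
\end{proof}

\appendix
\section{Basic properties of Leray--Hopf solutions}

The facts in this appendix are standard; for the torus, see \cite{FR08,Rom09}. We include proofs for the present setting. Recall that $\langle B(u,v),v\rangle=0$ for $u,v\in V$, and that the Sobolev and Agmon inequalities give
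\begin{gather}
\|B(u,v)\|_{-1}\le\|u\|_{L^4}\|v\|_{L^4},\qquad\|u\|_{L^4}^2\lesssim\|u\|^{1/2}\|u\|_1^{3/2},\label{B1}\\
\|B(u,w)\|_{i-1}+\|B(w,u)\|_{i-1}\lesssim\|u\|_1\|w\|_i^{1/2}\|w\|_{i+1}^{1/2},\qquad i=0,1.\label{B2}
\end{gather}
For a path with the regularity required in the definition of $\LL$, the function $v=u-W$ satisfies $\partial_tv=h-Lu-B(u)\in L^{4/3}_{\loc}(\R_+;V^*)$. The pairing
\begin{equation}\label{pair}
\langle\partial_tv,v\rangle=\langle h,v\rangle-\|u\|_1^2+\langle u,W\rangle_1+\langle B(u),W\rangle
\end{equation}
is locally integrable. Inequality \eqref{EI} says that $\mathcal E(t)\le\mathcal E(s)$, where
\[
\mathcal E(t):=\|v(t)\|^2-2\int_0^t\langle\partial_rv,v\rangle\,\dd r .
\]
Since $v$ is weakly continuous in $H$, the function $\mathcal E$ is lower semicontinuous. So \eqref{EI} is equivalent to the inequalities $\mathcal E(t)\le\mathcal E(0)$ and $(b-a)\mathcal E(t)\le\int_a^b\mathcal E$ for rational $0\le a<b\le t$. In particular, $\LL$ is a Borel set.

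\begin{lemma}\label{LA1}
The following properties hold.
\begin{enumerate}
\item If $u\in\LL$, then $\theta_su\in\LL$ for almost every $s$. If $u,u'\in\LL$ and $u'(0)=u(s)$ for some $s\ge0$, then the path that follows $u$ on $[0,s]$ and then follows $u'$ belongs to $\LL$.
\item Let $u_n\in\LL$ be such that $u_n(0)$ converges in $H$ and the noises $W_n$ converge in $C(\R_+;V)$ to some $W$. Then a subsequence of $u_n$ converges in $X$ to a path in $\LL$ with noise $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
A shift by $s$ adds the constant vector $g=W(s)\in V$ to $v$. The function $\langle v,g\rangle$ is absolutely continuous with derivative $\langle\partial_tv,g\rangle$, so the increments of $\mathcal E$ are unchanged. The first assertion follows, since these increments add up under concatenation.

By \eqref{B1}, on $[0,T]$ the right-hand side of \eqref{pair} for $u_n$ is at most $-\frac12\|u_n\|_1^2+C_T(1+\|v_n\|^2)$. By Gronwall's inequality, $u_n$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)$, and $\partial_tv_n$ is bounded in $L^{4/3}(0,T;V^*)$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges to some $u$ in $X$, in $L^2_{\loc}(\R_+;L^4)$, and weakly in $L^2_{\loc}(\R_+;V)$. We may also assume that $v_n(s)\to v(s)$ in $H$ for $s=0$ and for almost every $s$. The noise of $u$ is $W$, by the continuity of the maps \eqref{beta}.

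The quantities $\|v_n(t)\|^2$ and $\int_s^t\|u_n\|_1^2\dd r$ are lower semicontinuous under this convergence, and the other terms in \eqref{EI} and \eqref{pair} converge. Hence $u\in\LL$.
\end{proof}

Call a noise path $W$ \emph{admissible} if the solution of $\partial_tz+Lz=\partial_tW$, $z(0)=0$, is regular on all bounded intervals. This property is preserved by shifts. By \eqref{N1} and It\^o's formula for $\|z\|_1^2$, it holds almost surely for the Wiener process.

\begin{lemma}\label{LA2}
Let $W$ be admissible.
\begin{enumerate}
\item For $x\in V$, equation \eqref{NS2} has a unique maximal regular solution $S_t(x,W)$, $t<\tau(x)$. It is a measurable, non-anticipating function of $(x,W)$, and it is unbounded in $V$ if $\tau(x)<\infty$. For each $R$ there is $\rho$ such that $K_t^\rho(x,V)\to1$ as $t\to0$, uniformly in $x\in B_V(R)$.
\item If $u\in\LL$ has noise $W$ and $u(0)=x\in V$, then $u=S(x,W)$ on $[0,\tau(x))$.
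\item If $u\in\LL$ has noise $W$, then $\mathcal O(u)$ has full Lebesgue measure in $\R_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is the classical local theory \cite[Section~3]{Tem95}, applied to $y=u-z$. It rests on the estimate
\[
\frac{\dd}{\dd t}\|y\|_1^2+\|y\|_2^2\lesssim\|h\|^2+\|z\|_2^2+\|y+z\|_1^6,
\]
which follows from \eqref{B2}. This estimate bounds $\|y\|_1$ on a time interval that depends only on $R$, as long as $\sup\|z\|_1^2+\int\|z\|_2^2\,\dd s\le1$. The last condition holds on $[0,t]$ with probability tending to $1$ as $t\to0$.

Let $\bar u:=S(x,W)$, $\bar v:=\bar u-W$ and $T<\tau(x)$. Then $\bar v\in C([0,T];V)\cap H^1(0,T;H)$, so the product rule is valid for $\|\bar v\|^2$ and for $\langle v,\bar v\rangle$. Combining these two identities with \eqref{EI} for $s=0$, we find for $w:=u-\bar u$ that
\[
\|w(t)\|^2+2\int_0^t\|w\|_1^2\dd r\le-2\int_0^t\langle B(w,\bar u),w\rangle\dd r\lesssim\int_0^t\|\bar u\|_1\|w\|^{1/2}\|w\|_1^{3/2}\dd r .
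\]
The Young and Gronwall inequalities give $w=0$.

Finally, for almost every $s$ we have $u(s)\in V$ and $\theta_su\in\LL$. By the second assertion, such an $s$ either lies in the open set $\mathcal O(u)$ or is the left endpoint of one of its countably many components.
\end{proof}

\begin{lemma}\label{LA3}
The following properties hold.
\begin{enumerate}
\item \textbf{Energy estimate.} Let $\kappa_0:=\alpha_1/(4\BB_0)$ and $K:=\BB_0+2\|h\|^2/\alpha_1$. For $P\in\SSS(\mu)$ and $0<\kappa\le\kappa_0$,
\begin{equation}\label{energy}
\E_P\exp\Bigl(\kappa\int_0^t\|u\|_1^2\dd s\Bigr)\le e^{\kappa Kt}\int_He^{\kappa\|x\|^2}\mu(\dd x).
\end{equation}
\item \textbf{Conditioning.} Let $P$ be a solution. If $P\{\theta_su\in\LL\}=1$, which is true for $s=0$ and almost every $s$, then the conditional law of $\theta_su$ given $\FF_s$ belongs almost surely to $\SSS(u(s))$.
\item \textbf{Gluing.} Let $u$ be a process with paths in $\LL$, adapted to a filtration $\mathscr G_t$. Let $\sigma$ be a bounded stopping time such that the $\beta_j(\cdot\wedge\sigma)$ are independent $\mathscr G_t$-Brownian motions stopped at $\sigma$. If $u$ is continued after $\sigma$ according to a $\mathscr G_\sigma$-measurable element of $\SSS(u(\sigma))$, then the law of the resulting path is a solution.
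\item \textbf{Markov selections.} For any $a>0$ and $f\in C_b(V^*)$, there is a Markov selection such that, for every $x\in H$, the measure $P_x$ maximises $\int_0^\infty e^{-at}\E_Pf(u(t))\,\dd t$ over $P\in\SSS(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It\^o's formula for $\|W\|^2$ and $\langle v,W\rangle$ shows that, under any solution,
\begin{equation}\label{ito}
\mathcal E(t)=\|u(t)\|^2+2\int_0^t\bigl(\|u\|_1^2-\langle h,u\rangle\bigr)\dd s-\BB_0t-Y_t,\qquad Y_t:=2\int_0^t\langle u,\dd W\rangle .
\end{equation}
The inequality $\mathcal E(t)\le\mathcal E(0)$ gives $\frac32\int_0^t\|u\|_1^2\dd s\le\|u(0)\|^2+Kt+Y_t$. Since $\langle Y\rangle_t\le\kappa_0^{-1}\int_0^t\|u\|_1^2\dd s$, we obtain
\[
\kappa\int_0^t\|u\|_1^2\dd s\le\kappa\|u(0)\|^2+\kappa Kt+\kappa Y_t-\frac{\kappa^2}2\langle Y\rangle_t .
\]
The exponential of the last two terms is a supermartingale, and \eqref{energy} follows.

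In the second and third assertions, membership of the paths in $\LL$ follows from Lemma~\ref{LA1}. The Brownian property of the $\beta_j$ is a martingale problem, and is preserved by conditioning and gluing \cite[Theorems~6.1.2 and~6.1.3]{SV79}.

We turn to the last assertion. The Galerkin approximations of \eqref{NS2} satisfy \eqref{EI} with equality, with $W$ replaced by its projection, and the proof of Lemma~\ref{LA1} applies to them. The usual compactness argument \cite{FG95} thus shows that $\SSS(x)\ne\varnothing$. This set is clearly convex.

Let $x_n\to x$ in $H$ and $P_n\in\SSS(x_n)$. By Lemma~\ref{LA1}, the paths in $\LL$ whose initial value lies in $\{x,x_1,x_2,\dots\}$, and whose noise lies in a given compact subset of $C(\R_+;V)$, form a compact set. Hence $\{P_n\}$ is tight, and its limit points are carried by $\LL$. They belong to $\SSS(x)$ because the maps $\beta_j$ are continuous. Thus $\SSS(x)$ is compact and depends measurably on $x$; see \cite[Lemma~12.1.8]{SV79}.

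We now use the following result \cite[Theorem~2.8 and Lemma~2.10]{FR08}. Consider non-empty, convex, compact sets of laws on $C(\R_+;V^*)$, carried by weakly continuous $H$-valued paths and depending measurably on the initial point $x\in H$. If they are stable under conditioning and gluing at almost every time, then they admit a measurable selection that has the Markov property at almost every time. Moreover, the subsets of maximisers of $\int_0^\infty e^{-at}\E_Pf(u(t))\,\dd t$ satisfy the same hypotheses. We have verified these hypotheses for the sets $\SSS(x)$, and the proof is complete.
\end{proof}

\end{document}
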